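\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref,tikz}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}[1]{{\rm e}^{#1}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caF}{{\mathcal F}}
\newcommand{\caP}{{\mathcal P}}

\begin{document}

\title[A sharp phase rule for planar Ising models]{A sharp phase rule for planar Ising models with couplings of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{82B20; 82B23; 82B26; 82B44; 60K35}

\begin{abstract}
We consider the zero-field Ising model on the square or triangular lattice at positive temperature, with an arbitrary ergodic field of real coupling constants. We prove that (i) all stationary Gibbs measures are mixtures of at most six extremal ones, which form at most three phases up to spin flip; (ii) the number six is attained with bounded couplings; and (iii) such a model can have a first-order transition with latent heat. The upper bound needs no assumption on signs, moments or independence, and it applies in particular to the metastates of every nearest-neighbour spin glass on these lattices. Its proof combines a percolation argument with the Pfaffian structure of the model.
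\end{abstract}

\maketitle

\section{Introduction}

The combinatorial solutions of the planar Ising model, due to Kac and Ward \cite{KW}, Kasteleyn \cite{Kas} and Fisher \cite{Fis}, are valid for coupling constants of any sign. What is known about its Gibbs measures depends heavily on the signs being positive. For the homogeneous ferromagnet, Messager and Miracle-Sol\'e \cite{MM} showed that there are at most two extremal translation-invariant Gibbs measures, and Aizenman \cite{Aiz} and Higuchi \cite{Hig} removed the assumption of invariance. Raoufi \cite{Rao} treated invariant measures on amenable transitive graphs. For periodic planar ferromagnets the transition was located by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CDC}. These works use correlation inequalities that frustration destroys.

Athanasopoulos and Ueltschi \cite{AU} derived the free energy of the triangular lattice with three couplings of arbitrary sign, and they asked what can be said about the number of Gibbs measures in that situation. See \cite{dTR} for recent work on periodic frustrated models. The same question has a long history for random couplings, where the competing pictures of the spin glass phase predict either two pure states or infinitely many. In two dimensions, Newman and Stein \cite{NS1} proved that two ground states drawn from a metastate differ by at most one domain wall. Fluctuations of the free energy, in the spirit of Aizenman and Wehr \cite{AW}, give further restrictions \cite{ANSW,NS2}. These results on spin glasses concern independent couplings with a continuous law.

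We determine how many phases can coexist when the couplings are only assumed to be ergodic. The answer is \emph{three}, if a Gibbs measure is identified with its spin flip, and so there are at most \emph{six} extremal measures. The bound holds for periodic, quasi-periodic and random couplings alike, including the $\pm J$ model at any concentration. It cannot be improved, since we construct bounded couplings with exactly six extremal measures. A variant of the construction has latent heat. So the free-fermion structure does not force the transition to be continuous, but it does impose a phase rule.

The upper bound has two steps. The first is that independent samples from two different phases are separated, with positive probability, by exactly one infinite domain wall. This is a positive-temperature analogue of \cite{NS1}, and we obtain it with known tools: the arguments of Burton and Keane \cite{BK1,BK2}, and the two-replica clusters of Chayes, Machta and Redner \cite{CMR,MNS}, which we swap as in Sheffield's work \cite{She}. A related bound on the number of infinite two-replica clusters is due to Pei \cite{Pei}. A restriction on pairs does not limit the number of phases, and the second step is the new one. We show that the inverse Kasteleyn matrices of two phases differ by a matrix of rank two. In an extremal measure the $2\times2$ minors of this matrix between distant regions tend to zero, and we show that four matrices cannot have both properties. The Kasteleyn matrix that we use is equivalent to the Kac--Ward matrix, see \cite{CCK}.

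The example rests on the classical fact that a stacked triangulation has only one four-colouring up to permutation of the colours. The idea of thickening a hierarchical structure slowly, so that it resists noise and keeps a positive density, comes from H\"aggstr\"om and Mester \cite{HM}.

Our bound is the best possible one for the class of ergodic couplings, but it does not give the number of phases of a particular model. For independent symmetric couplings one expects a unique Gibbs measure at all positive temperatures, and we do not prove this.

The results are stated in Section \ref{sec results}. Section \ref{sec walls} deals with domain walls, and Section \ref{sec Kasteleyn} completes the proof of the upper bound. The examples are built in Section \ref{sec example}.

\section{The Ising model with ergodic coupling constants}
\label{sec results}

\subsection{The number of phases}

The sites are the points of $\bbZ^2$. The set $\caE$ of edges consists of the pairs $\{x,x+e_1\}$, $\{x,x+e_2\}$ and $\{x,x+e_1+e_2\}$. The faces of this graph are called \emph{triangles}, and two triangles are adjacent if they share a side. Let $J=(J_e)\in\bbR^\caE$ be coupling constants, in which the inverse temperature is absorbed. They may vanish, so the square lattice is a special case.

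For $\sigma\in\{-1,+1\}^{\bbZ^2}$ and $e=\{x,y\}$, the \emph{bond variable} is $\sigma_e=\sigma_x\sigma_y$. A probability measure $\mu$ is a \emph{Gibbs measure} for $J$ if, for each finite $\Lambda\subset\bbZ^2$, the conditional law of the spins in $\Lambda$ given the other spins is proportional to
\begin{equation}
\exp\Bigl\{\sum_{e\cap\Lambda\neq\emptyset}J_e\sigma_e\Bigr\}.
\end{equation}
We use the following facts from \cite[Chapter 7]{Geo}. A Gibbs measure is extremal if and only if it is trivial on the tail $\sigma$-algebra. Each Gibbs measure $\mu$ is the barycentre of a unique probability measure $w_\mu$ on extremal Gibbs measures. This $w_\mu$ is the law under $\mu$ of the limit of the conditional measures in increasing boxes, so it is affine in $\mu$ and measurable in $(J,\mu)$.

Let $\bar\mu$ be the image of $\mu$ under $\sigma\mapsto-\sigma$. A \emph{phase} is a set $\{\mu,\bar\mu\}$ with $\mu$ extremal; it has one or two elements. A function $f$ is \emph{even} if $f(-\sigma)=f(\sigma)$. If two extremal measures $\mu,\mu'$ agree on even local functions, then $\mu+\bar\mu=\mu'+\bar\mu'$, so they belong to the same phase.

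Now let $J$ be random. A \emph{stationary Gibbs measure} is a random probability measure $\mu$, defined jointly with $J$, which is almost surely a Gibbs measure for $J$, and such that the law of $(J,\mu)$ is invariant under the translations of $\bbZ^2$. It need not be a function of $J$. Stationary Gibbs measures exist whenever the law of $J$ is translation invariant, by averaging over translations and compactness. Periodic Gibbs measures for periodic couplings become stationary after a uniform random shift.

\begin{theorem}
\label{thm main}
Let the law of $J\in\bbR^\caE$ be translation invariant and ergodic. There exists a set $\caP(J)$ of extremal Gibbs measures, which depends on $J$ in a translation-covariant way, such that:
\begin{itemize}
\item[(a)] Almost surely $\caP(J)$ is the union of at most three phases. Its cardinality is almost surely constant, and at most six.
\item[(b)] Every stationary Gibbs measure is almost surely a convex combination of the elements of $\caP(J)$.
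\end{itemize}
\end{theorem}

The uniform mixture of $\caP(J)$ is stationary, so no element of $\caP(J)$ is superfluous. The theorem follows from the next statement, which is proved at the end of Section \ref{sec Kasteleyn}.

\begin{proposition}
\label{prop four}
Assume that $(J,\mu_0,\mu_1,\mu_2,\mu_3)$ has a translation-invariant law and that each $\mu_i$ is an extremal Gibbs measure for $J$. Then almost surely two of the $\mu_i$ belong to the same phase.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\mu$ be a stationary Gibbs measure. Then $\rho=\bbE[\mu\,|\,J]$ is a Gibbs measure that depends covariantly on $J$, and $w_\rho=\bbE[w_\mu\,|\,J]$. Given $J$, take four independent samples from $w_\rho$. By Proposition \ref{prop four} they almost surely do not belong to four different phases. So $w_\rho$ is carried by at most three phases. Its number of atoms is constant by ergodicity.

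Choose $\mu$ so that this number is maximal, and let $\caP(J)$ be the set of atoms of $w_\rho$. Let $\mu'$ be any other stationary Gibbs measure and $\rho'=\bbE[\mu'\,|\,J]$. Maximality, applied to $\frac12(\rho+\rho')$, shows that $w_{\rho'}$ is carried by $\caP(J)$. Then so is $w_{\mu'}$, almost surely. The choice $\mu'=\bar\mu$ shows that $\caP(J)$ is a union of phases.
\end{proof}

Planarity is essential. A ferromagnet with couplings between $x$ and $x+ke_i$, $i=1,2$, consists of $k^2$ independent models, and it has $2^{k^2}$ extremal periodic Gibbs measures at low temperature.

\subsection{Spin glasses}

A translation-covariant metastate, in the sense of \cite{AW,NS1}, is a law on Gibbs measures that depends covariantly on $J$. A sample from it is a stationary Gibbs measure. So is any limit in law, jointly with $J$, of the Gibbs measures on large tori with independent couplings. This gives the following consequence of Theorem \ref{thm main}.

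\begin{corollary}
Consider the square or triangular lattice with independent, identically distributed real couplings of any law, at any positive temperature. All translation-covariant metastates, including those obtained from periodic boundary conditions, are carried by mixtures of the same set of at most six pure states.
\end{corollary}

The scenarios in which such a metastate involves infinitely many pure states, namely replica symmetry breaking and chaotic pairs, are thus excluded at positive temperature on these lattices for every coupling law, whether continuous or not and whether symmetric or not.

\subsection{Triple points and latent heat}

For bounded couplings with a translation-invariant law, the pressure is the convex function
\begin{equation}
\label{def pressure}
p(\beta)=\lim_{\Lambda\nearrow\bbZ^2}\frac1{|\Lambda|}\,\bbE\log Z_\Lambda(\beta),\qquad
Z_\Lambda(\beta)=\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Bigl\{\beta\sum_{e\subset\Lambda}J_e\sigma_e\Bigr\},
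\end{equation}
where the limit is along squares. A jump of $p'$ is a latent heat.

\begin{theorem}\hfill
\label{thm example}
\begin{itemize}
\item[(a)] There exist ergodic couplings on the square lattice, taking finitely many values, for which $\caP(J)$ has exactly six elements.
\item[(b)] There exist ergodic couplings on the square lattice, taking finitely many values, for which $p$ is not differentiable at $\beta=1$.
\end{itemize}
\end{theorem}

This is in contrast with the translation-invariant models of \cite{AU}, where the singularity at the critical point is a logarithmic divergence of $p''$. The proof is in Section \ref{sec example}.

\section{Domain walls between two Gibbs measures}
\label{sec walls}

Let $\mu,\mu'$ be Gibbs measures for the same couplings, and let $(\sigma,\sigma')$ have law $\mu\otimes\mu'$. The \emph{colour} of a site $x$ is $\tau_x=\sigma_x\sigma'_x$. An edge joins sites of different colours if and only if $\sigma_e\neq\sigma'_e$, and each triangle has zero or two such sides. The duals of these edges therefore form disjoint loops and bi-infinite paths, which we call \emph{walls}. The sites along a wall form a walk of colour $+$ on one side and a walk of colour $-$ on the other.

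\begin{proposition}
\label{prop wall}
Assume that $(J,\mu,\mu')$ has a translation-invariant law. The following holds for almost all $(J,\mu,\mu')$. If $\mu(f)\neq\mu'(f)$ for some even local function $f$, then with positive $\mu\otimes\mu'$-probability there is exactly one infinite wall.
\end{proposition}

We use the bonds of \cite{CMR}. Given $(\sigma,\sigma')$, each edge with $J_e\sigma_e>0$ and $J_e\sigma'_e>0$ is declared open with probability $1-\e{-4|J_e|}$, independently of the others. All remaining edges are closed. Open clusters are monochromatic.

\begin{lemma}
\label{lem swap}
If almost surely there is a colour that has no infinite open cluster, then $\mu$ and $\mu'$ agree on even local functions.
\end{lemma}

\begin{proof}
In the joint law of spins and bonds, a closed edge has weight $\e{-2|J_e|}$ if $\sigma_e=\sigma'_e$, and weight $1$ otherwise. This weight depends only on the colours. So, for a finite set $C$ and on the event that all edges leaving $C$ are closed, flipping both $\sigma$ and $\sigma'$ on $C$ preserves the measure. It also preserves the colours and the open edges.

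Let $f$ be even, with finite support $A$. Let $E_\pm$ be the event that all open clusters of colour $\pm$ that meet $A$ are finite. On $E_-$ we flip the clusters of colour $-$ that meet $A$; this turns $(\sigma,\sigma')$ into $(\sigma',\sigma)$ on $A$. On $E_+\setminus E_-$ we flip those of colour $+$; this turns $(\sigma,\sigma')$ into $(-\sigma',-\sigma)$ on $A$. We have defined a measure-preserving involution of the almost sure event $E_-\cup E_+$ that changes the sign of $f(\sigma)-f(\sigma')$. Hence $\mu(f)=\mu'(f)$.
\end{proof}

In the next two lemmas $(J,\mu,\mu')$ is as in Proposition \ref{prop wall}, so that the couplings, spins and bonds have a translation-invariant joint law.

\begin{lemma}
\label{lem three walls}
Almost surely there are at most two infinite walls.
\end{lemma}

\begin{proof}
In a translation-invariant site percolation, almost surely no cluster splits into three or more infinite components when a finite set is removed \cite{BK1}. For almost all $(J,\mu,\mu')$ this holds $\mu\otimes\mu'$-almost surely for the sites of colour $+$. Fix such a triple. Suppose that there is a square $\Lambda$ such that, with positive probability, three infinite walls cross edges that meet $\Lambda$.

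Follow each of these walls in both directions, beyond the last such edge. We obtain six disjoint half-walls. Each one starts in a triangle with one vertex in $\Lambda$, and we extend it to that vertex. They cut the exterior of the square into six sectors, and a monochromatic path that avoids $\Lambda$ stays in a single sector. Along each half-wall there is an infinite walk of colour $+$ that avoids $\Lambda$ and starts at a neighbour of $\Lambda$. A sector borders two half-walls, so these walks occupy at least three sectors.

Now replace $\sigma'$ by $\sigma$ in $\Lambda$. Since $\mu'$ is a Gibbs measure, the resulting event still has positive probability. On this event the $+$ cluster containing $\Lambda$ has three infinite components outside $\Lambda$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem strip}
Almost surely, if there are exactly two infinite walls, then all open clusters between them are finite.
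\end{lemma}

\begin{proof}
An \emph{$r$-rung} is a self-avoiding path of adjacent triangles from one infinite wall to the other, which meets them only at its ends, and which crosses at most $r$ edges, all with $|J_e|\leq r$. There are $r$-rungs for $r$ large enough.

Consider the triangles of an infinite wall at which an $r$-rung starts. Those that are first or last along their wall form a set of at most four triangles. A random set with a translation-invariant law is almost surely empty or infinite, so this set is empty. Thus, if $r$-rungs exist, they occur arbitrarily far in both directions along the wall.

Given $(J,\sigma,\sigma')$, choose infinitely many disjoint $r$-rungs in each direction. Each of them crosses only closed edges with probability at least $\e{-4r^2}$, independently of the others. So almost surely this happens infinitely often in both directions. Any site between the walls is then enclosed by two such rungs and two finite pieces of the walls. No open edge crosses this curve.
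\end{proof}

\begin{proof}[Proof of Proposition \ref{prop wall}]
Remove the infinite walls from the plane. Within one of the remaining regions, all infinite monochromatic paths have the same colour. Indeed, no finite wall surrounds such a path, so a curve in the region that joins two of them crosses each finite wall an even number of times.

If there is no infinite wall, then one colour has no infinite path at all. If there are two, then one colour has infinite paths only between them, and it has no infinite open cluster by Lemma \ref{lem strip}. By Lemma \ref{lem three walls} the only other possibility is a single infinite wall. If this has probability zero, Lemma \ref{lem swap} shows that $\mu$ and $\mu'$ agree on even local functions.
\end{proof}

\section{The inverse Kasteleyn matrix}
\label{sec Kasteleyn}

\subsection{The matrix of a Gibbs measure}

We recall Fisher's graph \cite{Fis}. It has a \emph{node} $(t,e)$ for each triangle $t$ and each side $e$ of $t$. The three nodes of a triangle are joined by short links of weight $1$, oriented clockwise. The two nodes of an edge $e$ are joined by a long link of weight $\e{2J_e}$. Each unit square consists of a lower and an upper triangle, and we orient the long links from lower triangles to upper ones. Every face of this planar graph then has three clockwise links. Let $K$ be the antisymmetric matrix with $K(a,b)$ equal to the weight of the link from $a$ to $b$.

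A \emph{domain} is a finite set $D$ of triangles whose complement is connected. An edge is an interior edge if both of its triangles are in $D$, and a boundary edge if exactly one is. Let $\eta$ be the values on the boundary edges of the bond variables of some spin configuration. Let $K_{D,\eta}$ be the restriction of $K$ to the nodes of the triangles of $D$, without the nodes $(t,e)$ where $e$ is a boundary edge with $\eta_e=+1$.

Assignments of signs to the edges, with product $+1$ around every triangle, are the same as spin configurations up to a global flip. Those with boundary values $\eta$ correspond, inside $D$, to the dimer covers of the graph of $K_{D,\eta}$: the long link of $e$ is used when $\sigma_e=+1$, and this determines the short links. The weight of the cover is proportional to $\exp\sum J_e\sigma_e$. Since the complement of $D$ is connected, the bond variables of the triangles outside $D$ determine the spins of these triangles up to a flip. Hence, under any Gibbs measure, the conditional law of the interior bond variables given all others is this dimer measure. We denote it by $\langle\cdot\rangle_{D,\eta}$.

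Every node that is absent from $K_{D,\eta}$ is connected to infinity through absent nodes, so no cycle of the remaining graph surrounds it. Kasteleyn's theorem \cite{Kas} then shows that all nonzero terms of $\Pf K_{D,\eta}$ have the same sign. In particular we can define
\begin{equation}
G_{D,\eta}=-K_{D,\eta}^{-1}.
\end{equation}
A \emph{cell} is the set of nodes of the triangles in a square with integer corners. We say that it is inside $D$ if all sides of these triangles are interior edges.

\begin{lemma}
\label{lem local}
For each cell $X$ and $a,b\in X$ there is an even function $O^X_{ab}$ of the spins of the square, defined in a translation-covariant way and continuous in the couplings of the square, with the following property. If $X,Y$ are cells of disjoint squares inside $D$, then for $a,b\in X$ and $c,d\in Y$, and with $G=G_{D,\eta}$,
\begin{equation}
\label{local}
\begin{split}
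&\langle O^X_{ab}\rangle_{D,\eta}=G(a,b),\\
&\langle O^X_{ab}\,O^Y_{cd}\rangle_{D,\eta}=G(a,b)G(c,d)-G(a,c)G(b,d)+G(a,d)G(b,c).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $E_{ab}$ be the antisymmetric matrix $\delta_a\delta_b^{\sf T}-\delta_b\delta_a^{\sf T}$. Let $U$ be a set of nodes of $X$ whose long links leave $X$, with $|X\setminus U|$ even. Both $|X|$ and the perimeter of the square are even. So we can choose spins on the boundary of the square whose bond variables equal $+1$ precisely on the edges of $U$. Extending these spins to the square gives a dimer cover of $X\setminus U$, and $\Pf K_{X\setminus U}\neq0$ by Kasteleyn's theorem. Define $O^X_{ab}(U)$ by
\begin{equation}
\Pf\,(K+sE_{ab})_{X\setminus U}=\bigl(1+s\,O^X_{ab}(U)\bigr)\Pf K_{X\setminus U}.
\end{equation}
We view it as a function of the spins, by letting $U$ be given by the edges of the boundary of the square where $\sigma_e=+1$.

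Expand $\Pf(K_{D,\eta}+sE_{ab}+tE_{cd})$ as a sum over pairings, and fix the pairs that are contained neither in $X$ nor in $Y$. They use sets $U\subset X$ and $V\subset Y$. The sum over the remaining pairs is the product of the Pfaffians on $X\setminus U$ and on $Y\setminus V$, up to a sign that does not depend on the entries. Comparing with $s=t=0$ gives
\begin{equation}
\frac{\Pf(K_{D,\eta}+sE_{ab}+tE_{cd})}{\Pf K_{D,\eta}}=\bigl\langle(1+sO^X_{ab})(1+tO^Y_{cd})\bigr\rangle_{D,\eta}.
\end{equation}
We get \eqref{local} by differentiating at $s=t=0$, using ${\rm d}\log|\Pf K|=\frac12{\rm Tr}\,(K^{-1}{\rm d}K)$.
\end{proof}

For a Gibbs measure $\mu$ we define the antisymmetric matrix
\begin{equation}
G_\mu(a,b)=\mu(O^X_{ab}).
\end{equation}
It is the average over $\eta$ of $G_{D,\eta}(a,b)$ for any large domain $D$, so it does not depend on $X$. The map $(J,\mu)\mapsto G_\mu$ commutes with translations. Let $Q_n$ be the set of triangles in $[-n,n]^2$. If $\mu$ is extremal, backward martingale convergence gives
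\begin{equation}
\label{martingale}
G_{Q_n,\eta}(a,b)\longrightarrow G_\mu(a,b)\qquad\text{almost surely and in }L^1(\mu).
\end{equation}

\begin{lemma}
\label{lem extremal}
Let $\mu$ be an extremal Gibbs measure.
\begin{itemize}
\item[(a)] For cells $X,Y$ of disjoint squares,
\[
\Cov_\mu(O^X_{ab},O^Y_{cd})=G_\mu(a,d)G_\mu(b,c)-G_\mu(a,c)G_\mu(b,d).
\]
\item[(b)] Given $J$, the matrix $G_\mu$ determines the phase of $\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take $D=Q_n$ in \eqref{local} and let $n\to\infty$. For (b), consider distinct edges with long links $(a_i,b_i)$, $1\leq i\leq m$. Under $\langle\cdot\rangle_{Q_n,\eta}$, the probability that all their bond variables are $+1$ is $\prod_iK(a_i,b_i)$ times the Pfaffian of $G_{Q_n,\eta}$ on $(a_1,b_1,\dots,a_m,b_m)$. This is the usual formula for dimer correlations, obtained by differentiating $\Pf K_{Q_n,\eta}$ in the weights. By \eqref{martingale} it holds for $\mu$ and $G_\mu$. These probabilities determine $\mu$ on even local functions.
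\end{proof}

\subsection{A single wall is a perturbation of rank two}

\begin{lemma}
\label{lem rank}
Let $\mu,\mu'$ be extremal Gibbs measures for $J$. If with positive $\mu\otimes\mu'$-probability there is exactly one infinite wall, then $G_\mu-G_{\mu'}$ has rank at most two.
\end{lemma}

\begin{proof}
Suppose first that $\eta,\eta'$ differ on exactly two boundary edges of a domain $D$. The index sets of $K_{D,\eta}$ and $K_{D,\eta'}$ then differ by two nodes. If both nodes belong to the same matrix, then the other matrix is obtained by deleting two rows and columns. If one belongs to each, we identify them, and the matrices differ in one row and one column. By Schur's formula in the first case and by the resolvent identity in the second, $G_{D,\eta}-G_{D,\eta'}$ has rank at most two on the common nodes.

Let $n<m$. Remove from $Q_m$ the triangles that can be reached from outside $Q_m$ by following a wall that has not yet entered $Q_n$. What remains is a random domain $D\supset Q_n$. Let $\eta,\eta'$ be the boundary values of $\sigma,\sigma'$, and let $\caF$ be generated by $D$ and by the bond variables of $\sigma$ and $\sigma'$ on the triangles outside $D$. The event $\{D=D_0\}$ depends only on the bond variables of the triangles outside $D_0$. So, for fixed $a,b$ and large $n$,
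\begin{equation}
\mu\otimes\mu'\bigl[O^X_{ab}(\sigma)\,\big|\,\caF\bigr]=G_{D,\eta}(a,b),\qquad
\mu\otimes\mu'\bigl[O^X_{ab}(\sigma')\,\big|\,\caF\bigr]=G_{D,\eta'}(a,b).
\end{equation}
Moreover $\caF$ is contained in the $\sigma$-algebra of the bond variables of the triangles outside $Q_n$. By \eqref{martingale} and Jensen's inequality, these two variables converge in $L^1$ to $G_\mu(a,b)$ and $G_{\mu'}(a,b)$ as $n\to\infty$, uniformly in $m$.

The values $\eta,\eta'$ differ only where a wall coming from outside $Q_m$ first enters $Q_n$. Suppose that there is exactly one infinite wall, and that it meets $Q_n$. For $m$ large, $Q_m$ contains all finite walls that meet $Q_n$, and also the part of the infinite wall between its first and last visits to $Q_n$. Then $\eta$ and $\eta'$ differ on exactly two edges. We can therefore choose $m=m(n)$ so that this event has a probability that stays bounded away from zero as $n\to\infty$. Consequently each finite submatrix of $G_\mu-G_{\mu'}$ is a limit of matrices of rank at most two.
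\end{proof}

\subsection{Four phases cannot coexist}

We treat matrices as bilinear forms on finitely supported vectors, and functions on the nodes as linear forms. An antisymmetric matrix of rank two can be written as $(\varphi\wedge\psi)(u,v)=\varphi(u)\psi(v)-\psi(u)\varphi(v)$, where $\varphi,\psi$ span its space of rows.

\begin{proof}[Proof of Proposition \ref{prop four}]
Write $G_i=G_{\mu_i}$. For a cell $X$, consider the finite-dimensional vector formed by the couplings of its square and the restrictions of $G_0,\dots,G_3$ to $X\times X$. By Poincar\'e recurrence, almost surely every cell $X$ has translates $Y_n$, going to infinity, whose vectors converge to the vector of $X$. Fix a realisation for which this holds, and for which Proposition \ref{prop wall} holds for all pairs. Suppose that the four phases are different.

Let $A_i=G_i-G_0$ for $i=1,2,3$. By Proposition \ref{prop wall} and Lemmas \ref{lem extremal}\,(b) and \ref{lem rank}, all $A_i$ and all $A_i-A_j$, $i\neq j$, have rank exactly two. Let $P_i$ be the plane spanned by the rows of $A_i$. Choose $X$ so large that restriction to $X$ is injective on $P_1+P_2+P_3$, and let $Y_n$ be as above. Identifying $Y_n$ with $X$ by translation, we have
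\begin{equation}
\label{recurrence}
A_i|_{Y_n\times Y_n}\longrightarrow A_i|_{X\times X}.
\end{equation}
The functions $O^{Y_n}_{cd}$ are uniformly bounded because the couplings converge. Since $\mu_i$ is tail trivial, their covariances with $O^X_{ab}$ tend to zero. By Lemma \ref{lem extremal}\,(a),
\begin{equation}
\label{minors}
G_i(u,v)\,G_i(u',v')-G_i(u,v')\,G_i(u',v)\longrightarrow0,\qquad i=0,1,2,3,
\end{equation}
for all $u,u'\in\bbR^X$ and all bounded sequences $v,v'\in\bbR^{Y_n}$. We omit the dependence on $n$ from the notation. The entries of $G_i$ between $X$ and $Y_n$ may be unbounded, and we make no assumption about them.

\smallskip
\emph{Step 1: the matrices $A_1,A_2,A_3$ are linearly independent.}
Since $A_i$ has rank two, the minor in \eqref{minors} with $A_i$ in place of $G_i$ equals $A_i(u,u')A_i(v,v')$. Subtracting \eqref{minors} for $0$ from \eqref{minors} for $i$, we find that
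\begin{equation}
L_n(A_i)+A_i(u,u')\,A_i(v,v')\longrightarrow0,
\end{equation}
where $L_n$ is linear and does not depend on $i$. By \eqref{recurrence}, a relation $\sum_ic_iA_i=0$ therefore implies $\sum_ic_i\,A_i\otimes A_i=0$. If $A_j=cA_i$ with $i\neq j$, this gives $c^2=c$, which is impossible as $A_j\neq0$ and $A_j\neq A_i$. The only other possible relation is $A_3=c_1A_1+c_2A_2$ with $c_1c_2\neq0$, and it is excluded by looking at the coefficient of $A_1\otimes A_2$.

\smallskip
The planes $P_i$ are thus distinct. Any two of them meet in a line, since otherwise $A_i-A_j$ would have rank four. So either all three contain a common line, or their pairwise intersections are three independent lines.

\smallskip
\emph{Step 2: the case of a common line.}
Here $A_i=g\wedge\varphi_i$, and $g,\varphi_1,\varphi_2,\varphi_3$ are independent by Step 1. Let $u_0,u_1,u_2,u_3\in\bbR^X$ be dual to these four forms. Let $v_0\in\bbR^{Y_n}$ be the translate of $u_0$, and let $t=g(v_0)$.

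By \eqref{recurrence}, $g|_{Y_n}$ is nonzero for large $n$, and each limit point of $g|_{Y_n}/\|g|_{Y_n}\|$ lies in all three planes $P_i|_X$. Such a limit point is a multiple of $g|_X$. Hence $t\neq0$ for large $n$, and $t^{-1}g|_{Y_n}\to g|_X$. Also $A_i(v_0,\cdot)|_{Y_n}\to A_i(u_0,\cdot)|_X=\varphi_i|_X$. The four limits are independent, so there are bounded sequences $v_1,v_2,v_3\in\bbR^{Y_n}$ with $g(v_k)=0$ and $A_i(v_0,v_k)=\delta_{ik}$. The latter says that $\varphi_i(v_k)=\delta_{ik}/t$. For $i,j,k\in\{1,2,3\}$ we get
\begin{equation}
A_i(u_0,v_k)=\delta_{ik}/t,\qquad A_i(u_j,v_0)=-t\,\delta_{ij},\qquad A_i(u_j,v_k)=0.
\end{equation}
Let us set
\begin{equation}
\ell_i=A_i(u_0,v_0),\quad M_{jk}=G_0(u_j,v_k),\quad x_j=G_0(u_j,v_0)/t,\quad y_k=t\,G_0(u_0,v_k).
\end{equation}
We apply \eqref{minors} to $(u,u',v,v')=(u_0,u_j,v_0,v_k)$ and subtract the case of $G_0$ from the case of $G_i$. This gives
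\begin{equation}
\label{key}
\ell_iM_{jk}+\delta_{ij}\,y_k-\delta_{ik}\,x_j+\delta_{ij}\delta_{ik}\longrightarrow0,\qquad i,j,k\in\{1,2,3\}.
\end{equation}
After relabelling and passing to a subsequence, $|\ell_1|\geq|\ell_2|$ and $|\ell_1|\geq|\ell_3|$. For $j,k\in\{2,3\}$, Eq.\ \eqref{key} gives $\ell_1M_{jk}\to0$, and therefore $\ell_2M_{jk}\to0$ and $\ell_3M_{jk}\to0$. The choices $(i,j,k)=(2,2,3)$, $(2,3,2)$ and $(3,3,3)$ in \eqref{key} now read
\begin{equation}
y_3\to0,\qquad x_3\to0,\qquad y_3-x_3+1\to0,
\end{equation}
which is a contradiction.

\smallskip
\emph{Step 3: the case of three independent lines.}
Here $A_1=c_1\,\varphi_2\wedge\varphi_3$, $A_2=c_2\,\varphi_1\wedge\varphi_3$ and $A_3=c_3\,\varphi_1\wedge\varphi_2$, with independent $\varphi_j$ and nonzero $c_j$. As in Step 2, there are numbers $t_j\neq0$ such that $t_j^{-1}\varphi_j|_{Y_n}\to\varphi_j|_X$. By \eqref{recurrence} we have $t_jt_k\to1$ for $j\neq k$, so $t_j^2\to1$. We can thus choose $u_1,u_2,u_3\in\bbR^X$ and bounded $v_1,v_2,v_3\in\bbR^{Y_n}$, both dual to $\varphi_1,\varphi_2,\varphi_3$.

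Let $M_{jk}=G_0(u_j,v_k)$. Passing from $G_0$ to $G_3$ adds $c_3$ to $M_{12}$ and $-c_3$ to $M_{21}$. The minor with rows $1,3$ and columns $1,2$ changes by $-c_3M_{31}$. The minor with rows $1,2$ and columns $1,3$ changes by $c_3M_{13}$. So $M_{13}\to0$ and $M_{31}\to0$ by \eqref{minors}. Passing from $G_0$ to $G_2$ changes the minor with rows and columns $1,3$ by $c_2(M_{13}-M_{31}+c_2)$. This tends to $c_2^2\neq0$, in contradiction with \eqref{minors}.
\end{proof}

\section{A model with six Gibbs measures}
\label{sec example}

Call a triple $s=(s_1,s_2,s_3)\in\{\pm1\}^3$ \emph{mixed} if it is not constant. There are six mixed triples. The sign in the minority is $s_0=s_1s_2s_3$, and we associate with $s$ the three triples
\begin{equation}
\label{rule}
(s_3,s_0,s_1),\qquad(s_1,s_0,s_2),\qquad(s_2,s_0,s_3).
\end{equation}
One checks the following directly.
\begin{itemize}
\item[(R1)] Each of the three maps in \eqref{rule} is a permutation of the mixed triples that commutes with $s\mapsto-s$.
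\item[(R2)] For each mixed $s$, the minority signs of the three triples are in three different positions.
\item[(R3)] If $s_0$ is replaced by $-s_0$, one of the three triples becomes constant.
\end{itemize}
We build nested blocks that pass a mixed triple from large scales to small ones by this rule. By (R1) no information is lost. By (R2) the free energy differences of the sub-blocks cancel, so that no parameter needs to be tuned. By (R3) it is enough to penalise constant triples.

\subsection{The blocks}

Only edges of the square lattice are used. Let $\kappa$ and the integer $W$ be large, and let $w_k=W+k$. The block $B_k$ is a rectangle of sites equipped with couplings. It has three \emph{ports}, numbered from left to right and at mutual distances at least $w_k$. A port is a row of $w_k$ consecutive vertical edges that leave the block through its top side. The spins at the far ends of the ports are the \emph{external spins}. The block $B_0$ is a square of side $10W$ in which all couplings vanish, including those of the ports.

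\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=0.82]
\draw[dashed] (-0.3,-2) rectangle (12.6,3.5);
\foreach \x in {1,5,9}{
  \filldraw[fill=black!12] (\x,0) rectangle (\x+2,1.6);
  \node at (\x+1,0.8) {$B_{k-1}$};}
\begin{scope}[line width=2.2pt]
\draw[black!55] (2,1.6)--(2,2.5)--(10,2.5)--(10,1.6) (6,1.6)--(6,2.5);
\draw[blue!70!black] (2.6,1.6)--(2.6,2)--(5.4,2)--(5.4,1.6)
  (4,2)--(4,-1.5)--(12.6,-1.5) (2,-0.5)--(6,-0.5);
\draw[red!75!black] (6.6,1.6)--(6.6,2)--(9.4,2)--(9.4,1.6)
  (8,2)--(8,-1)--(12.6,-1) (6,-0.5)--(10,-0.5);
\draw[green!45!black] (2,-0.5)--(0.3,-0.5)--(0.3,3.1)--(12.6,3.1)
  (1.4,1.6)--(1.4,3.1) (10.6,1.6)--(10.6,3.1)
  (11.7,3.1)--(11.7,-0.5)--(10,-0.5);
\end{scope}
\foreach \x in {2,6,10}{
  \filldraw[fill=white] (\x,-0.5) circle (0.21);
  \node at (\x,-0.5) {\scriptsize $-$};}
\node at (4,2.77) {\small $0$};
\node[right] at (12.6,-1.5) {\small $1$};
\node[right] at (12.6,-1) {\small $2$};
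\node[right] at (12.6,3.1) {\small $3$};
\end{tikzpicture}
\caption{The block $B_k$ before its reflection in the diagonal. The thick lines are the wires $0,1,2,3$, and the circles are the antiferromagnetic contacts.}
\label{fig block}
\end{figure}

To make $B_k$, place three translates of $B_{k-1}$ in a row, with gaps and margins of width $20w_k$. In the free space draw the four disjoint \emph{wires} of Fig.\ \ref{fig block}, as follows. A \emph{contact} is a set of $w_k$ parallel edges between two adjacent rectangles.
\begin{itemize}
\item Each wire is a tree of disjoint rectangles, all of whose sides have at least $w_k$ sites. The edges inside a rectangle have coupling $\kappa$. Consecutive rectangles of a wire are joined by a contact with coupling $2$.
\item Any two of the wires $1,2,3$ are joined by one contact with coupling $-1$.
\item The ports of the three sub-blocks end in rectangles of the wires $(3,0,1)$, $(1,0,2)$ and $(2,0,3)$ respectively.
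\item The wires $1,2,3$ end on the right side, where they carry the ports of $B_k$. These have coupling $2$.
\item All other new edges have coupling $0$.
\end{itemize}
Finally reflect the picture in the diagonal, which brings the ports to the top side.

The number of rectangles, contacts and ports involved in one step is at most an absolute constant $N$. The side lengths $(a,b)$ of $B_{k-1}$ become $(b+40w_k,3a+80w_k)$. So both sides of $B_k$ tend to infinity, and they are at most $CW3^{k/2}$ with $C$ absolute. The $3^{k-1}$ copies of $B_1$ in $B_k$ therefore have a density that is bounded below uniformly in $k$, and so do the copies of $B_2$. For $W$ large, each rectangle of step $k$ has at most $\e{w_k}$ boundary sites.

The next lemma says that a rectangle acts on its contacts like a single spin.

\begin{lemma}
\label{lem rigid}
For each $\delta>0$ there exists $\kappa=\kappa(N,\delta)$ with the following property. Let $R$ be a rectangle with sides of at least $w\geq2$ sites and with at most $\e w$ boundary sites. Let $U$ be a set of at most $Nw$ boundary sites, and let $\Delta_R$ be the number of spins of $U$ that are in the minority. Under the Ising measure $\nu_R$ with coupling $\kappa$ and free boundary conditions,
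\[
\nu_R\bigl(\e{100\Delta_R}\bigr)\leq\e{\delta w}.
\]
\end{lemma}

\begin{proof}
The duals of the edges with $\sigma_e=-1$ split into edge-disjoint loops and self-avoiding arcs from the boundary to the boundary. An arc $\gamma$, crossing $|\gamma|$ edges, cuts $R$ in two parts. Let $d(\gamma)$ be the smaller of the numbers of sites of $U$ in these parts. Flipping that part, for every arc, makes the boundary spins constant. Hence $\Delta_R\leq\sum_\gamma d(\gamma)$.

An arc with $|\gamma|<w$ cannot join opposite sides, and it cuts off at most $|\gamma|$ consecutive boundary sites. So $d(\gamma)\leq N|\gamma|$ for all arcs. Moreover, an arc of length $n<w$ with $d(\gamma)>0$ starts within distance $n$ of $U$ along the boundary. There are at most $2nNw3^n$ of these, and at most $\e w3^n$ arcs of length $n\geq w$. Both numbers are at most $Nw9^n$.

By the Peierls argument, given edge-disjoint arcs are all present with probability at most $\prod\e{-2\kappa|\gamma|}$. Thus
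\begin{equation}
\nu_R\bigl(\e{100\Delta_R}\bigr)\leq\prod_{\gamma:\,d(\gamma)>0}\bigl(1+\e{(100N-2\kappa)|\gamma|}\bigr)\leq\exp\Bigl\{Nw\sum_{n\geq1}\bigl(9\,\e{100N-2\kappa}\bigr)^n\Bigr\},
\end{equation}
and it suffices to take $\kappa$ large.
\end{proof}

We fix $\epsilon=10^{-3}$ and $\kappa=\kappa(N,\epsilon/N)$. We then take $W\geq100$ so large that, besides the condition above, $2^N\leq\e{\epsilon W}$ and $\sum_{k\geq0}\e{-w_k/4}\leq0.1$.

\subsection{Passing a triple through the scales}

For each rectangle $R$ of step $k$, let $U$ be the set of its sites that belong to a contact, to a port of $B_k$, or to a port of a sub-block. Let $t_R$ be the majority sign on $U$, a tie being decided by the spin of a fixed site. Let $t=(t_R)$ and $\Delta=\sum_R\Delta_R$. For a mixed triple $s$, the \emph{ideal} value of $t$ is the one in which all rectangles of wire $j$ have sign $s_j$, for $j=0,1,2,3$.

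We identify a triple $s$ with the configuration of external spins that equals $s_j$ on port $j$. We say that external spins $\xi$ of $B_k$ are \emph{near} $s$ if they differ from $s$ on at most $w_k/100$ sites.

\begin{lemma}
\label{lem step}
Let $k\geq2$ and let $\xi$ be near a mixed triple $s$. Under the Gibbs measure in $B_k$ with external spins $\xi$, the probability that $t$ is ideal and $\Delta\leq w_k/200$ is at least $1-\e{-w_k/4}$. On this event, the external spins of the three sub-blocks are near the triples \eqref{rule}.
\end{lemma}

\begin{proof}
Let $F_k(\xi)$ be the logarithm of the partition function of $B_k$ with external spins $\xi$. It is even in $\xi$. Let $m_k$ be its maximum over mixed triples. We first show by induction that, for $k\geq1$,
\begin{equation}
\label{induction}
F_k(s)\geq m_k-\tfrac1{10}w_k\quad\text{for mixed }s,\qquad F_k(s)\leq m_k-w_k\quad\text{for constant }s.
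\end{equation}
Note that $F_0$ is constant.

Write $w=w_k$, and let $\nu$ be the product of the measures $\nu_R$ of step $k$. By Lemma \ref{lem rigid}, $\nu(\e{100\Delta})\leq\e{\epsilon w}$. By symmetry, $t$ is uniform under $\nu$ and independent of $\Delta$. Up to an additive constant,
\begin{equation}
F_k(\xi)=\log\nu\bigl(\e{\Phi_\xi}\bigr).
\end{equation}
Here $\Phi_\xi$ is the sum of $J_e\sigma_e$ over the contacts of step $k$ and the ports of $B_k$, plus the values of $F_{k-1}$ at the external spins of the three sub-blocks. It depends only on the spins in the sets $U$. At most two edges leave a rectangle from a given site, so a spin flip changes $\Phi_\xi$ by at most $8$. If $\Phi_\xi(t)$ denotes its value when each rectangle $R$ has constant spin $t_R$, then $|\Phi_\xi-\Phi_\xi(t)|\leq8\Delta$. Since $\nu(\e{-8\Delta})\geq1/\nu(\e{8\Delta})$ and $2^N\leq\e{\epsilon w}$, we obtain
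\begin{equation}
\label{Laplace}
\Bigl|\log\nu\bigl(\e{\Phi_\xi}\bigr)-\max_t\Phi_\xi(t)\Bigr|\leq2\epsilon w.
\end{equation}

For mixed $s$ and ideal $t$, all ferromagnetic contacts and ports are satisfied, and exactly one antiferromagnetic contact is violated. Let $c$ be their total contribution to $\Phi_s(t)$. By (R2), the value $\Phi^*=\Phi_s(t)$ is \emph{the same for all mixed $s$}. By \eqref{induction} for $k-1$, or trivially if $k=1$,
\begin{equation}
\Phi^*\geq c+3m_{k-1}-0.2\,w.
\end{equation}
For any $s$ and $t$, the sub-blocks contribute at most $3m_{k-1}$. A violated ferromagnetic contact or port costs $4w$, and a violated antiferromagnetic contact costs $2w$. The pairs $(s,t)$ other than the ideal ones are of three kinds.
\begin{itemize}
\item Some ferromagnetic contact or port of step $k$ is violated. Then $\Phi_s(t)\leq c-2w+3m_{k-1}\leq\Phi^*-1.8\,w$.
\item None is violated and $s$ is constant. Then all three antiferromagnetic contacts are violated, and the same bound holds.
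\item None is violated, $s$ is mixed, and wire $0$ has sign $-s_0$. If $k=1$ then $\Phi_s(t)=\Phi^*$. If $k\geq2$, then by (R3) and \eqref{induction} we have $\Phi_s(t)\leq c+3m_{k-1}-w_{k-1}\leq\Phi^*-0.7\,w$.
\end{itemize}
So $\max_t\Phi_s(t)$ equals $\Phi^*$ for mixed $s$, and it is at most $\Phi^*-1.8\,w$ for constant $s$. Together with \eqref{Laplace} this proves \eqref{induction}.

Now let $k\geq2$ and $\xi=s$. By \eqref{Laplace} and the bounds above, the probability that $t$ is not ideal is at most $\e{2\epsilon w-0.7w}\,\nu(\e{8\Delta})\leq\e{-0.69w}$. The probability that $\Delta>w/200$ is at most
\begin{equation}
\e{2\epsilon w}\,\nu\bigl(\e{8\Delta}\,1_{\Delta>w/200}\bigr)\leq\e{3\epsilon w-92w/200}\leq\e{-0.45w}.
\end{equation}
If $\xi$ is only near $s$, then $|\Phi_\xi-\Phi_s|\leq0.04\,w$, and probabilities increase by a factor of at most $\e{0.08w}$. The total is less than $\e{-w/4}$. The last claim of the lemma holds because $w_k/200\leq w_{k-1}/100$.
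\end{proof}

\begin{proof}[Proof of Theorem \ref{thm example}]
(a) Let $k\geq3$ be odd, so that all copies of $B_1$ in $B_k$ are translates of $B_1$. For mixed $s$, let $\mu_{k,s}$ be the Gibbs measure in $B_k$ with external spins $s$. Fix a copy of $B_1$. Using the Markov property, we apply Lemma \ref{lem step} successively to the copies of $B_k,B_{k-1},\dots,B_2$ that contain it. With probability at least $0.9$ the event of the lemma occurs at every step. The external spins of our copy are then near $\pi(s)$, where by (R1) $\pi$ is a permutation of the mixed triples that depends only on the copy.

Extend the couplings by zero outside $B_k$, extend the measures arbitrarily, and move the origin to a uniformly chosen site of $B_k$. By compactness, the couplings and the six measures converge jointly in law along a subsequence. The limit $(J,(\mu_s))$ has a translation-invariant law, and each $\mu_s$ is a Gibbs measure for $J$, because both sides of $B_k$ tend to infinity.

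Let $E_s$ be the event that the spins on the external sites of $B_1$, placed with its lower left corner at the origin, are near $s$. These are six disjoint local events. Consider the condition that there be a permutation $\pi$ with $\mu_s(E_{\pi(s)})\geq0.9$ for all $s$. It is a closed condition, and the copies of $B_1$ have a density bounded below. So it has positive probability in the limit, and hence in some ergodic component of the limit. When it holds, the matrix $(\mu_s(E_{\pi(s')}))_{s,s'}$ is strictly diagonally dominant and the six measures are linearly independent. In that component $J$ is ergodic and each $\mu_s$ is a stationary Gibbs measure. Theorem \ref{thm main} then gives $|\caP(J)|=6$.

\smallskip
(b) Let $\mu$ be a stationary Gibbs measure for bounded couplings, and let $H_\Lambda=\sum_{e\subset\Lambda}J_e\sigma_e$. By Jensen's inequality and the Gibbs property,
\begin{equation}
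(\beta-1)\,\mu(H_\Lambda)\leq\log\mu\bigl(\e{(\beta-1)H_\Lambda}\bigr)\leq\log Z_\Lambda(\beta)-\log Z_\Lambda(1)+O(|\partial\Lambda|).
\end{equation}
So $u(\mu)=\lim|\Lambda|^{-1}\bbE\,\mu(H_\Lambda)$ is a subgradient of $p$ at $\beta=1$. The pressure and its one-sided derivatives are the averages of those of the ergodic components. It is therefore enough to find couplings with a translation-invariant law, and two stationary Gibbs measures with different values of $u$.

Take mixed triples $s'\neq\pm s$. By (R1), they send to each copy of $B_2$ two triples that are neither equal nor opposite. So one of its antiferromagnetic contacts joins wires whose ideal signs agree for $s$ and disagree for $s'$. By Lemma \ref{lem step}, the average of $\sigma_e$ over this contact has mean at least $0.9\cdot0.99-0.1>\frac12$ under $\mu_{k,s}$, and mean less than $-\frac12$ under $\mu_{k,s'}$. We pass to the limit as in (a), and write $\mu=\mu_s$ and $\mu'=\mu_{s'}$. Then the set
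\begin{equation}
\mathcal A=\bigl\{e:\ J_e=-1,\ \mu(\sigma_e)-\mu'(\sigma_e)\geq1\bigr\}
\end{equation}
has positive mean density.

Dilate the square lattice by a factor $2$. Replace each edge with $J_e\neq0$ by two edges in series, with couplings $J',J''$ such that $\tanh J'\tanh J''=\tanh J_e$. All other edges get coupling zero. Summing over the middle spin at inverse temperature $\beta$ gives a factor $\exp\{a_e(\beta)+b_e(\beta)\sigma_e\}$, where $\tanh b_e(\beta)=\tanh(\beta J')\tanh(\beta J'')$. Thus
\begin{equation}
\label{derivative}
b_e(1)=J_e,\qquad b_e'(1)=\sinh(2J_e)\Bigl(\frac{J'}{\sinh2J'}+\frac{J''}{\sinh2J''}\Bigr).
\end{equation}
By the first identity, $\mu$ and $\mu'$ extend to Gibbs measures $\tilde\mu,\tilde\mu'$ for the new couplings. If the pairs $(J',J'')$ are chosen in a covariant way, these measures are stationary after a uniform shift in $\{0,1\}^2$. Given the two end spins, the two edges contribute on average $a_e'(1)+b_e'(1)\sigma_e$ to $H_\Lambda$. Summing over the horizontal and the vertical edge that start at the origin,
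\begin{equation}
\label{latent}
u(\tilde\mu)-u(\tilde\mu')=\frac14\,\bbE\sum_eb'_e(1)\bigl(\mu(\sigma_e)-\mu'(\sigma_e)\bigr).
\end{equation}

For $J_e=-1$ the value of $b'_e(1)$ depends on the pair $(J',J'')$. Indeed, as $J''\to\infty$ we have $J'=-1+O(\e{-2J''})$, so by \eqref{derivative} the quantity $b'_e(1)+1$ is nonzero and of order $J''\e{-2J''}$. Fix one pair for each of the values $-1,2,\kappa$. If \eqref{latent} is nonzero, we are done. Otherwise, use on the edges of $\mathcal A$ a second pair with a different value of $b'_e(1)$. This changes \eqref{latent} by a nonzero amount, and the proof is complete.
\end{proof}

\renewcommand{\refname}{\small References}
\end{document}
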